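\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gen}[1]{\langle #1\rangle}
\newcommand{\Zcl}[1]{\overline{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Optimal Bounds for Zariski Closures of Matrix Groups]
{Optimal Bounds for the Equations of the Zariski Closure of a Finitely Generated Matrix Group}
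\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nosan, Pouly, Schmitz, Shirmohammadi, and Worrell showed that equations
for the Zariski closure of a group generated by rational $n\times n$
matrices of height at most~$h$ can be computed in tenfold exponential
time. We prove that the worst-case degree of these equations is
$(n^{\Theta(1)}\log h)^{n-1}$, with an upper bound that is independent of
the number of generators. The vanishing ideal can therefore be computed
in time $(n\log h)^{O(n^3)}$ per generator. This is optimal for explicit
equations in the matrix entries, which may need
$(n\log h)^{\Omega(n^3)}$ monomials. We also bound the degree over every
finitely generated field of positive characteristic, where the worst
case turns out to be doubly exponential.
\end{abstract}
\maketitle

\section{Introduction}

The Zariski closure of a matrix group records all the polynomial
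identities satisfied by the entries of its elements. Derksen, Jeandel,
and Koiran~\cite{DJK} showed, in every characteristic, that equations for
the closure can be computed from a finite set of generators. Their
algorithm decides the strict emptiness problem for measure-once quantum
automata, and it underlies the computation of the polynomial invariants
of affine programs~\cite{HOPW}.

The cost of these applications depends on how large the equations are.
The first answer was given by Nosan, Pouly, Schmitz, Shirmohammadi, and
Worrell~\cite{NPSSW}. For a set $S\subseteq\GL_n(\QQ)$ with entries of
height at most~$h$, they bounded the degree of a basis of the vanishing
ideal by
\[
  (\log h)^{2^{|S|^{\exp^6(\mathrm{poly}(n))}}},
\]
where $\exp^6$ is a tower of six exponentials. Their main theorem
computes such a basis in time exponential in this quantity. Their
examples show only that degrees $n$ and $\log h$ can be necessary.

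\subsection{Contributions}
We close this gap. Throughout, $k$ is a field with algebraic
closure~$K$, and $n\ge2$. As in~\cite{NPSSW}, we identify $\GL_n(K)$ with
the hypersurface $y\det x=1$ in $K^{n^2+1}$, where $x=(x_{ij})$.
Logarithms of real numbers are in base~$2$. The \emph{height} of an
algebraic number is its absolute multiplicative Weil height; for a
reduced fraction $a/b$ this is $\max(|a|,|b|)$.

\subsubsection*{Degree Bound}
Our first theorem gives the exact exponent of $\log h$, and the
dependence on~$n$ up to the value of one constant.

\begin{theorem}[Degree bound]\label{th:degree}\leavevmode
\begin{enumerate}[(i)]
\item Let $k$ be a number field, let $h\ge2$, and let
$S\subseteq\GL_n(k)$ be a finite set with entries of height at most~$h$.
The vanishing ideal of $\Zcl{\Gen S}$ is generated by $y\det x-1$ and
polynomials in $k[x]$ of degree at most
\[ (n^{c}\log h)^{n-1}. \]
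The constant $c$ is effective and depends only on $[k:\QQ]$.
\item For all $n\ge2$ and $h\ge8$ there is a set $S$ of $n-1$ diagonal
matrices in $\GL_n(\QQ)$, with entries of height at most~$h$, such that
every set of polynomials in $x,y$ defining $\Zcl{\Gen S}$ has a member of
degree at least
\[ \bigl(\tfrac1{64}\,n^{1/2}\log h\bigr)^{n-1}. \]
\end{enumerate}
\end{theorem}

\subsubsection*{Complexity of Computing the Closure}
The resulting algorithm takes singly exponential time, and the size of
the output gives a matching lower bound.

\begin{theorem}[Main result]\label{th:main}\leavevmode
\begin{enumerate}[(i)]
\item Given a non-empty finite set $S\subseteq\GL_n(\QQ)$ with entries of
height at most $h\ge2$, one can compute deterministically, in
$|S|\cdot(n\log h)^{O(n^3)}$ bit operations, polynomials in $\QQ[x]$ that
together with $y\det x-1$ generate the vanishing ideal of
$\Zcl{\Gen S}$.
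\item For all sufficiently large $n$ and all $h\ge8$, there is such an
input with $|S|=O(n)$ for which every set of polynomials in~$x$ defining
$\Zcl{\Gen S}$ inside $\GL_n(\Zcl\QQ)$ has a member with
$(n\log h)^{\Omega(n^3)}$ monomials.
\end{enumerate}
\end{theorem}

Part~(ii) counts only non-zero coefficients, so it applies to the sparse
encoding. For the dense encoding, the same lower bound follows from
Theorem~\ref{th:degree}(ii) even when $y$ is allowed. Neither bound
concerns implicit descriptions of the closure, such as circuits or a
basis of the Lie algebra.

\subsubsection*{Positive Characteristic}
We know of no earlier complexity bound in characteristic $p>0$. A
finitely generated field $k$ of characteristic~$p$ is the function field
of a normal projective variety over $\FF_q$, the algebraic closure of
$\FF_p$ in~$k$. Fix such a variety. Orders of poles are taken along its
prime divisors.

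\begin{theorem}\label{th:charp}
Let $k$ be as above, let $b\ge1$, and let $S\subseteq\GL_n(k)$ be a finite
set such that all poles of the entries of $S\cup S^{-1}$ have order at
most~$b$. The vanishing ideal of $\Zcl{\Gen S}$ is generated by
polynomials in $k[x,y]$ of degree at most
\[ b^{\,n^2}\cdot 2^{\,C|S|^{n-1}},\qquad\text{where } C=q^{O(n^6)}. \]
For $k=\FF_q(t_1,\dots,t_e)$, given as part of the input, such generators
can be computed in doubly exponential time.
\end{theorem}

Examples~\ref{ex:gens} and~\ref{ex:poles} show that the exponent $n-1$ is
optimal, that the exponent $n^2$ is optimal up to a constant factor, and
that doubly exponential degrees occur.

\subsection{Overview}\label{sec:overview}
We fix the notation and outline the proof of
Theorem~\ref{th:degree}(i). We write $\Gamma:=\Gen S$ and
$G:=\Zcl\Gamma$, and $G^\circ$ for the identity component. A \emph{word}
is a product of elements of $S\cup S^{-1}$. See~\cite{Spr} for the
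structure theory of linear algebraic groups.

\subsubsection{Bounded Sets}
Call a subset of $\GL_n(K)$ \emph{$d$-bounded} if it is cut out in
$\GL_n(K)$ by polynomials in $K[x]$ of degree at most~$d$. Translation and
conjugation preserve this property, and a union of $m$ such sets is
$md$-bounded. For a subgroup $H$, let $I_d(H)$ be the space of
polynomials in $K[x]$ of degree at most $d$ that vanish on~$H$, and let
$H^{[d]}$ be its zero set in $\GL_n(K)$. Thus $H$ is $d$-bounded exactly
when $H=H^{[d]}$. The next lemma, proved in Appendix~\ref{app}, says that
passing from the set to its ideal costs nothing.

\begin{lemma}\label{lem:hull}
Let $K$ have characteristic zero and let $H\le\GL_n(K)$. Then $H^{[d]}$ is
a group, and its vanishing ideal is generated by $I_d(H)$ and
$y\det x-1$.
\end{lemma}

Vanishing on $\Gamma$ is a system of linear conditions over~$k$. Hence, in
any characteristic, the polynomials of degree at most $d$ vanishing on
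$G$ have a basis with coefficients in~$k$.

\subsubsection{Finite Groups}
We use three classical facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Every linear algebraic group over $K$ has a finite
subgroup that meets all of its components \cite[Thm.~1.1]{Bri}.
\item\label{F2} Finite subgroups of $\GL_r(\QQ)$ have order at most
$(2r)!$ \cite[Ch.~IX]{New}.
\item\label{F3} (Schreier's Lemma.) A subgroup of index $f$ in $\Gamma$ is
generated by at most $f|S|$ words, each of length less than~$2f$.
\end{enumerate}

\subsubsection{Heights}
Let $k,S,h$ be as in Theorem~\ref{th:degree}(i), and let $\hgt$ be the
logarithm of the height. We need only the following properties, for
$\alpha,\beta\in K^\times$.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $\hgt(\alpha\beta)\le\hgt\alpha+\hgt\beta$, and
$\hgt(\alpha^j)=|j|\hgt\alpha$ for $j\in\ZZ$.
\item\label{H2} If $[k(\alpha):k]\le f$ and $\alpha$ is not a root of
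unity, then $\hgt\alpha\ge c_0/f^2$. Here $c_0>0$ is effective and
depends only on $[k:\QQ]$.
\item\label{H3} If $\alpha$ is an eigenvalue of a word of length~$\ell$,
then $\hgt\alpha=O(\ell n^3\log h)$.
\end{enumerate}
The first is standard, the second is a weak form of Dobrowolski's
theorem~\cite{Dob}, and the third is checked in Appendix~\ref{app}. In
Sections~\ref{sec:comp}--\ref{sec:upper}, $k$ is a number field unless
stated otherwise, and implied constants depend only on $[k:\QQ]$.

\subsubsection{The Reductive Quotient}\label{sub:red}
Choose a basis of $k^n$ adapted to a composition series for~$\Gamma$.
Then $G$ is block upper triangular. Let $\pi$ send a block triangular
matrix to its block diagonal part, and put
\[ L:=\pi(G)=\Zcl{\pi(\Gamma)},\qquad H:=L^\circ,\qquad U:=G\cap\ker\pi. \]
The group $\pi(\Gamma)$ acts semisimply on $k^n$, hence on $K^n$, so $H$
is reductive. The group $U$ is unipotent, hence connected. It is
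therefore the unipotent radical of~$G$, and $[G:G^\circ]=[L:H]$. Since
$\pi$ preserves eigenvalues, \ref{H3} also holds for words in $\pi(S)$.

\subsubsection{Main Argument}
Let $T$ be a maximal torus of~$H$. In a basis in which $T$ is diagonal, its
\emph{relation lattice} is
\[ \Lambda(T):=\{a\in\ZZ^n: t_1^{a_1}\cdots t_n^{a_n}=1
   \text{ for all }\diag(t_1,\dots,t_n)\in T\}. \]
Up to a permutation of the coordinates, it does not depend on the basis.
We show in Section~\ref{sec:comp} that $[L:H]\le n^{O(n)}$, and in
Section~\ref{sec:rel} that $\Lambda(T)$ has generators of norm
$n^{O(n)}(\log h)^{n-1}$. Section~\ref{sec:lift} turns equations for $T$
into equations for $H$, and equations for $L$ into equations for~$G$.

The central step is the bound on $\Lambda(T)$. The direct approach passes
to a subgroup of index up to $n!$ and to a field of degree up to $n!$, and
a box principle in dimension $n$ then raises these losses to the $n$th
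power. We instead let $\Gamma$ and the Galois group act together on the
relations and treat each isotypic component separately. An irreducible
module of dimension $\delta$ needs only index and degree $n^{O(\delta)}$.
Symmetry ensures that this loss is raised only to the multiplicity $\mu$
of the module, and $\delta\mu\le n$.

\section{Component Lemma}\label{sec:comp}

We start with a standard estimate for torsion points of tori, valid over
any field. For a $k$-torus $E$ and an element $\sigma$ of the absolute
Galois group of~$k$, let $\sigma_*$ be the induced automorphism of the
cocharacter lattice $Y$ of~$E$. It has finite order.

\begin{lemma}\label{lem:torsion}
Let $N$ be a positive integer invertible in~$k$, and suppose that $\sigma$
raises the $N$th roots of unity to the power $u\ge2$. The number of
$N$-torsion points in $E(k)$ divides $\det(u\sigma_*-1)$. In particular,
it is at most $(u+1)^{\dim E}$.
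\end{lemma}
\begin{proof}
The $N$-torsion of $E$ is $Y\otimes\mu_N\cong Y/NY$, on which $\sigma$
acts as $u\sigma_*$. The kernel of $u\sigma_*-1$ on $Y/NY$ has the same
order as its cokernel, which is a quotient of $Y/(u\sigma_*-1)Y$. The
eigenvalues of $u\sigma_*-1$ are non-zero and have modulus at most $u+1$.
\end{proof}

Over $\QQ$, apply this with $u=2$ for odd $N$, and with $u=3$ for $N$ a
power of~$2$. Restriction of scalars then gives, for a torus over a
number field,
\begin{equation}\label{eq:torsion}
 |E(k)_{\mathrm{tors}}|\le 12^{[k:\QQ]\dim E}.
\end{equation}
Let $J(n)$ be the least number such that every finite subgroup of
$\GL_n(\mathbb C)$ has an abelian normal subgroup of index at most~$J(n)$.
Collins~\cite{Col} proved, using the classification of finite simple
groups, that $J(n)=(n+1)!$ for $n\ge71$. Thus $J(n)\le n^{O(n)}$.

\begin{lemma}[Component Lemma]\label{lem:comp}
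If $G$ is the closure of any subgroup of $\GL_n(k)$, then
$[G:G^\circ]\le n!\,J(n)\,12^{[k:\QQ]n}\le n^{O(n)}$.
\end{lemma}
\begin{proof}
By Section~\ref{sub:red}, it suffices to bound $[L:H]$. Let $T$ be a
maximal torus of~$H$, let $C$ be the centraliser of $H$ in~$L$, and let
$Z:=C\cap H$ be the centre of~$H$.

By conjugacy of maximal tori, $L=H\cdot N_L(T)$. The group
$N_L(T)/C_L(T)$ permutes the weights of $T$ on $K^n$ faithfully, so its
order is at most~$n!$. An automorphism of $H$ that fixes $T$ pointwise is
conjugation by an element of~$T$ \cite[Thm.~9.6.2]{Spr}. Hence
$C_L(T)\subseteq TC$, and $[L:HC]\le n!$.

It remains to bound $HC/H\cong C/Z$. Since $C^\circ\subseteq Z$,
\ref{F1} gives $C=ZF$ with $F$ finite. Choose an abelian subgroup $F_0$ of
index at most $J(n)$ in~$F$, and put $A:=ZF_0$. Then $[C:A]\le J(n)$. As
$Z\subseteq T$ is central in~$C$, the group $A$ is diagonalisable.

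Every component of $L$ contains a $k$-point, and so is stable under
$\Gal(K/k)$. The group $C$ is stable too. Hence so is each coset
$aZ=C\cap aH$ with $a\in A$. The linear span of $A$ is thus a
diagonalisable algebra defined over~$k$, and its units form a $k$-torus
$E$ of dimension at most~$n$. The stability of the cosets says that $A/Z$
consists of $k$-points of the torus $E/Z$. By~\eqref{eq:torsion},
$[A:Z]\le12^{[k:\QQ]n}$.
\end{proof}

\section{Relation Lemma}\label{sec:rel}

We keep the notation of Section~\ref{sub:red}, with $S$ and $h$ as in
Theorem~\ref{th:degree}(i). We write $\|\cdot\|$ for the maximum norm.

\begin{lemma}[Relation Lemma]\label{lem:rel}
For a maximal torus $T$ of $H$, the lattice $\Lambda(T)$ is generated by
vectors of norm at most $n^{O(n)}(\log h)^{n-1}$.
\end{lemma}
\begin{proof}
Replace $S$ and $\Gamma$ by their images under~$\pi$, and put
$\Lambda:=\Lambda(T)$. This lattice consists of the integer vectors
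orthogonal to all cocharacters of~$T$. It suffices to find integer vectors
of the stated size that span $\Lambda_\QQ$. Indeed, a basis of
$\Lambda_\QQ$ chosen among them, together with the lattice points of the
parallelepiped it spans, generates~$\Lambda$. This costs a factor of at
most~$n$.

\emph{Reduction to determinants.}
Let $K^n=V_1\oplus\dots\oplus V_m$ be the isotypic decomposition
under~$H$. Diagonalise $T$ in an adapted basis, and let
$E\subseteq\QQ^n$ be the space of vectors that are constant on each of the
$m$ blocks. Over~$\QQ$, the cocharacters of $T$ are spanned by the central
cocharacters and the coroots. The former lie in $E$ by Schur's Lemma. The
latter lie in $E^\perp$, because each character
$\psi_i(g):=\det(g|_{V_i})$ is trivial on the derived group of~$H$. Hence
\[ \Lambda_\QQ=(\Lambda_\QQ\cap E^\perp)\oplus(\Lambda_\QQ\cap E). \]
The first summand is the space orthogonal to the coroots and to the
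indicator vectors of the blocks. The entries of a coroot are the weights
of an $n$-dimensional representation of $\SL_2$, so they are less than $n$
in absolute value. By Cramer's rule, this summand is spanned by integer
vectors of norm at most $n!\,n^n$. The integer points of the second
summand are identified, with the same norm, with
\[ R:=\{a\in\ZZ^m:\psi_1^{a_1}\cdots\psi_m^{a_m}=1\text{ on }H\}. \]
Here we use that a character of $H$ is determined by its restriction
to~$T$. Since $H$ is connected, $\ZZ^m/R$ is torsion-free.

\emph{Symmetries.}
Both $\Gamma$ and $\Gal(K/k)$ permute the $V_i$. For $g\in H$,
$\gamma\in\Gamma$, and $\sigma\in\Gal(K/k)$, we have
\[ \psi_{\gamma i}(\gamma g\gamma^{-1})=\psi_i(g),\qquad
   \psi_{\sigma i}(\sigma g)=\sigma(\psi_i(g)). \]
So $R$ is stable under the group $W\le\mathfrak S_m$ generated by all these
permutations. Consequently, $R_\QQ$ is the sum of its intersections with
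the isotypic components of the $\QQ[W]$-module~$\QQ^m$.

Fix an isotypic component $M$ with $M\cap R\ne0$. It is a sum of $\mu$
copies of an irreducible $\QQ[W]$-module of dimension $\delta$, where
$\delta\mu\le n$. Let $N$ be the kernel of $W$ on~$M$, and let
$f:=|W/N|$. The group $W/N$ acts faithfully on a single copy, so by
\ref{F2}
\begin{equation}\label{eq:f}
 f^{\mu}\le\bigl((2\delta)!\bigr)^\mu\le(2n)^{2n}.
\end{equation}
Put $M_\ZZ:=M\cap\ZZ^m$. The quotient $M_\ZZ/(M\cap R)$ is free abelian,
of some rank~$r$. As $M\cap R_\QQ$ is a non-zero submodule,
\begin{equation}\label{eq:r}
 r\le\delta(\mu-1).
\end{equation}

\begin{claim}\label{cl:span}
$M$ is spanned by integer vectors of norm at most $f^2$.
\end{claim}
\begin{proof}
The indicator vectors of the $N$-orbits span $(\QQ^m)^N$, which
contains~$M$. The projection of this space onto $M$ is
$f^{-1}\sum_{w\in W/N}c_ww$, with $c_w=\sum_\chi\chi(1)\chi(w^{-1})$. Here
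$\chi$ ranges over the distinct complex irreducible characters occurring
in~$M$, a Galois-stable set. So $c_w\in\ZZ$ and
$|c_w|\le\sum_\chi\chi(1)^2\le f$. Apply $\sum_w c_ww$ to the indicator
vectors.
\end{proof}

\begin{claim}\label{cl:count}
There is a positive integer $B=O(f^3n^4\log h)$ such that, for every
integer $X\ge1$, the vectors of $M_\ZZ$ of norm at most $X$ fall into at
most $(BX)^r$ classes modulo~$R$.
\end{claim}
\begin{proof}
Let $\Gamma'$ and $\Gal(K/k')$ be the subgroups of $\Gamma$ and
$\Gal(K/k)$ that induce permutations in~$N$. Both have index at most~$f$.
For an $N$-orbit $O$, the space $V_O:=\bigoplus_{i\in O}V_i$ is stable
under $\Gamma'$ and defined over~$k'$. Each $a\in M_\ZZ$ has a constant
value $a_O$ on~$O$, and so defines a homomorphism
\[ \psi^a\colon\Gamma'\to k'^\times,\qquad
   \psi^a(\gamma):=\prod_O\det(\gamma|_{V_O})^{a_O}. \]
The same formula defines a character of $\Zcl{\Gamma'}$, whose identity
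component is~$H$. Thus $a\in R$ if and only if $\psi^a(\Gamma')$ is
finite.

By \ref{F3}, $\Gamma'$ is generated by a finite set $S'$ of words of
length less than $2f$. Put
\[ \nu(a):=\max_{\gamma\in S'}\hgt\psi^a(\gamma). \]
By \ref{H1}, $\nu$ is subadditive, satisfies $\nu(ja)=|j|\nu(a)$, and
vanishes on $M\cap R$. So it is well defined on $M_\ZZ/(M\cap R)$. If
$a\notin R$, some $\psi^a(\gamma)$ with $\gamma\in S'$ is not a root of
unity, and \ref{H2} gives $\nu(a)\ge c_0/f^2$. On the other hand,
$\psi^a(\gamma)$ is a product of powers of the $n$ eigenvalues
of~$\gamma$, with exponents bounded by $\|a\|$. So \ref{H3} gives
$\nu(a)\le B_0\|a\|$ with $B_0=O(fn^4\log h)$.

Let $B$ be the least integer exceeding $2B_0f^2/c_0$. Suppose that two
vectors of norm at most $X$ have images in $M_\ZZ/(M\cap R)\cong\ZZ^r$ that
differ by $BX\cdot z$. Then $BX\nu(z)\le2B_0X$, so $\nu(z)<c_0/f^2$ and
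$z=0$. Distinct images therefore remain distinct in $(\ZZ/BX\ZZ)^r$.
\end{proof}

\emph{The box principle.}
Put
\[ Q:=2(Bnf^2)^{\mu-1},\qquad X:=nf^2Q, \]
and let $R'$ be the $\QQ$-span of the vectors of $M\cap R$ of norm at
most~$X$. By~\eqref{eq:f}, $X\le n^{O(n)}(\log h)^{n-1}$, so we are done if
$R'=M\cap R_\QQ$.

Suppose not. Since $W$ preserves the norm, $R'$ is a submodule. Its
codimension in $M\cap R_\QQ$ is therefore at least~$\delta$, and
$\dim M/R'\ge r+\delta$. By Claim~\ref{cl:span}, there are
$u_1,\dots,u_{r+\delta}\in M_\ZZ$ of norm at most $f^2$ that are linearly
independent modulo~$R'$. Consider the $Q^{r+\delta}$ vectors
$\sum_j z_ju_j$ with integers $0\le z_j<Q$. They and their differences have
norm at most~$X$. By~\eqref{eq:r},
\[ Q^{r+\delta}>Q^r(Bnf^2)^{\delta(\mu-1)}\ge(BX)^r. \]
By Claim~\ref{cl:count}, two of them are congruent modulo~$R$. Their
difference lies in~$R'$, contradicting the choice of the~$u_j$.
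\end{proof}

\section{From Tori to Groups}\label{sec:lift}

We now show that $\Lambda(T)$ controls the equations of~$H$.

\begin{lemma}\label{lem:reductive}
Let $H\le\GL_n(K)$ be connected and reductive, with maximal torus~$T$.
Suppose that $\Lambda(T)$ is generated by vectors of norm at most
$\tau\ge1$. Then $H$ is $d$-bounded for $d:=\max(n^3,\,n!\,n\tau)$.
\end{lemma}
\begin{proof}
We may assume that $H$ is non-trivial. Let $g\in H^{[d]}$; we show that
$g\in H$. By Lemma~\ref{lem:hull}, we are free to multiply $g$ by elements
of~$H$.

\emph{Step 1: $g$ normalises $H$.}
The entries of $\det(x)\Ad(x)$ are polynomials of degree~$n$. The
condition $\Ad(x)\Lie H\subseteq\Lie H$ is thus expressed in degree~$n$,
and so it holds for~$g$. Hence $g$ normalises~$H$. After multiplying by an
element of~$H$, we may assume that $g$ normalises $T$ and a Borel subgroup
of $H$ containing~$T$.

\emph{Step 2: $g$ centralises $T$.}
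For $x\in H$, the map $\Ad(x)-1\colon\Lie H\to\mathfrak{gl}_n$ has rank at
most $\dim H-\dim T$, because this is so on the dense set of conjugates of
elements of~$T$. The condition is the vanishing of minors of size at
most~$n^2$, so it is expressed in degree at most~$n^3$. It therefore holds
for $x=gt$, for all $t\in T$.

Now $\Ad(gt)$ permutes the root spaces, by a permutation independent
of~$t$. If $O$ is an orbit of roots, then $\Ad(gt)^{|O|}$ acts on the sum
of the corresponding root spaces by the scalar
$c_O\prod_{\alpha\in O}\alpha(t)$, where $c_O\neq0$ does not depend on~$t$.
The roots in $O$ are all positive or all negative, so this scalar is a
non-constant function of~$t$. Choose $t$ for which none of these scalars
is~$1$. The fixed space of $\Ad(gt)$ in $\Lie H$ then lies in $\Lie T$, and
by the rank condition it equals $\Lie T$. So $g$ centralises~$T$.

\emph{Step 3: $g$ can be made diagonal.}
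As in the proof of Lemma~\ref{lem:comp}, $g$ acts on $H$ as conjugation by
an element of~$T$. We may thus assume that $g$ centralises~$H$. The linear
forms in $I_d(H)$ show that $g$ lies in the span of~$H$, which is a
semisimple algebra. Being central in it, $g$ is diagonalisable. Choose a
basis in which both $g$ and $T$ are diagonal.

\emph{Step 4: $g\in T$.}
Let $\mathfrak S_n$ act on diagonal matrices by permuting their entries.
We claim that $gT\subseteq\bigcup_{w\in\mathfrak S_n}w(T)$. Suppose that
$z\in gT$ lies outside this union. Among invertible diagonal matrices,
$T$ is cut out by binomials of degree at most $n\tau$. A general linear
combination $P$ of them vanishes at no permutation of~$z$. The polynomial
$\prod_w P\circ w$ is symmetric, of degree at most $n!\,n\tau$. Evaluated
on the eigenvalues of a matrix, it is therefore a polynomial of degree at
most $d$ in the entries. It vanishes on~$H$, since the semisimple part of
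each element of $H$ is conjugate into~$T$. It does not vanish at
$z\in H^{[d]}$, a contradiction.

Since $gT$ is irreducible of dimension $\dim T$, it equals some $w(T)$. It
then contains the identity, and $g\in T$.
\end{proof}

The unipotent radical needs only equations of small degree.

\begin{lemma}\label{lem:unipotent}
With the notation of Section~\ref{sub:red}, if $L$ is $d$-bounded then $G$
is $\max(d,n^2)$-bounded.
\end{lemma}
\begin{proof}
By Mostow's theorem~\cite{Mos}, $G=L'\ltimes U$ for a subgroup $L'$ that
acts semisimply on~$K^n$. Each subspace in the flag defining the blocks has
an $L'$-stable complement in the next one. After conjugating by a block
unitriangular matrix, we may therefore assume that $L'$ is block diagonal,
and then $L'=\pi(L')=L$.

Now $x\in G$ if and only if $x$ is block upper triangular, $\pi(x)\in L$,
and $\pi(x)^{-1}x\in U$. Put $z:=\pi(x)^{-1}x-1$. As $U=\exp(\Lie U)$, the
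last condition reads
\[ \sum_{j=1}^{n-1}\frac{(-1)^{j-1}}{j}\,z^j\in\Lie U. \]
The entries of $\det(\pi(x))\,z$ are polynomials of degree at most~$n$.
Multiplying by $\det(\pi(x))^{n-1}$ gives equations of degree at most
$n(n-1)$.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{th:degree}(i)]
By Lemmas~\ref{lem:rel} and~\ref{lem:reductive}, $H$ is
$n^{O(n)}(\log h)^{n-1}$-bounded. By Lemma~\ref{lem:comp}, $L$ is a union
of $n^{O(n)}$ cosets of~$H$, so it satisfies a bound of the same form. By
Lemma~\ref{lem:unipotent}, so does~$G$. Thus $G=G^{[d]}$ for
$d=\lfloor(n^c\log h)^{n-1}\rfloor$ and a suitable~$c$.
Lemma~\ref{lem:hull}, applied with a basis of $I_d(G)$ over~$k$, completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
Take $c$ to be an integer and put $d:=(n^c\lceil\log h\rceil)^{n-1}$. We
compute $I_d(G)$ by the method of M\"uller-Olm and Seidl~\cite{MS}, as
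in~\cite{NPSSW}, and account for the bit size. Let $v(g)\in\QQ^N$ list the
monomials of degree at most $d$ in the entries of~$g$. Here
\[ N\le(d+1)^{n^2}\le(n\log h)^{O(n^3)}. \]
For each $s\in S$ there is an invertible matrix $A_s$ with
$v(sg)=A_sv(g)$.

Start with $\mathcal B:=\{1\}$. While some $s\in S$ and $g\in\mathcal B$
have $v(sg)$ outside the span of $v(\mathcal B)$, add $sg$ to
$\mathcal B$. There are fewer than $N$ additions. The final span is stable
under all the $A_s$, hence under their inverses, so it is the span of
$v(\Gamma)$. Output a basis of its annihilator; this is a basis of
$I_d(G)$.

Every matrix $g$ encountered is a product of at most $N$ generators, so
the entries of $v(g)$ have $O(dNn^2\log h)$ bits. Linear algebra over
$\QQ$ takes polynomial time, so the total cost is
$|S|\cdot(dNn\log h)^{O(1)}$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{The Degree}
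The following construction adapts the one used by H{\aa}stad~\cite{Has}
for threshold gates and by Alon and Vu~\cite{AV} for ill-conditioned
matrices. We add a parameter $b$ that carries the dependence on the
height.

\begin{proof}[Proof of Theorem~\ref{th:degree}(ii)]
Let $b:=\lfloor\log h\rfloor-1$, so that $b\ge2$ and $2b\ge\log h$. Index
the coordinates by $0,\dots,n-1$. Identify an index $i$ with the set of
positions of the ones in its binary expansion, and let $|i|$ be the size
of this set. For $0\le i<n$, define vectors $u_i,\chi_i\in\ZZ^n$ by
\[ u_i(j):=\begin{cases}1&\text{if }i\subseteq j,\\0&\text{otherwise,}\end{cases}
   \qquad \chi_i(j):=(-1)^{|i\setminus j|}. \]
Then $2^{|i|}u_i=\sum_{l\subseteq i}\chi_l$. The $u_i$ form a unitriangular
matrix, so the $\chi_i$ are a basis of~$\QQ^n$. For $1\le i<n$, put
\[ r_i:=b\chi_{i-1}-u_i,\qquad g_i:=\diag\bigl(2^{r_i(0)},\dots,2^{r_i(n-1)}\bigr). \]
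The entries of $g_i$ have height at most $2^{b+1}\le h$. Let
$S:=\{g_1,\dots,g_{n-1}\}$.

The character $t\mapsto t^a$ is trivial on $S$ if and only if $a$ is
orthogonal to every~$r_i$. In terms of the integers
$\xi_i:=\langle a,\chi_i\rangle$, this says
\[ \xi_i=2^{|i|}b\,\xi_{i-1}-\sum_{l\subsetneq i}\xi_l\qquad(1\le i<n). \]
So the solutions form a lattice of rank one. Let $a$ be its generator with
$\xi_0\ge1$. Then $G$ is the group of diagonal matrices $t$ with $t^a=1$.

We show by induction that $\xi_i\ge2^{|i|-1}b\,\xi_{i-1}\ge2\xi_{i-1}$. If
this holds below~$i$, then $\xi_0,\dots,\xi_{i-1}$ are positive with sum at
most $2\xi_{i-1}$. Hence $\xi_i\ge(2^{|i|}b-2)\xi_{i-1}$, which suffices
because $2^{|i|-1}b\ge2$.

At least $(n-2^l)/2$ of the integers $0\le i<n$ have a one in
position~$l$. Summing over $0\le l<\lceil\log n\rceil$ gives
$\sum_{i<n}|i|\ge\frac n2\log n-n$. Therefore
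\[ n\|a\|\ge\xi_{n-1}\ge(b/2)^{n-1}\,n^{n/2}\,2^{-n}. \]
Since $2^{n+1}\sqrt n\le16^{n-1}$ for $n\ge2$, we obtain
\begin{equation}\label{eq:a}
 \tfrac12\|a\|\ge\bigl(\tfrac1{64}\,n^{1/2}\log h\bigr)^{n-1}.
\end{equation}

Any set of polynomials defining $G$ has a member that does not vanish on
all invertible diagonal matrices. If its degree is~$d$, it restricts to a
non-zero Laurent polynomial with exponents in $[-d,d]^n$. Distinct
characters of $G$ are linearly independent, so two of these exponents
differ by a non-zero multiple of~$a$. Hence $2d\ge\|a\|$.
\end{proof}

\subsection{The Number of Monomials}
The groups above have a binomial equation. To force long equations, we
replace one coordinate by a determinant. The next lemma is in the spirit of
Haj\'os's observation that a univariate polynomial with a non-zero root of
high multiplicity has many terms.

\begin{lemma}\label{lem:sparse}
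Let $X$ be an $m\times m$ matrix of variables, where $m\ge2$, and let
$D:=(m-1)^2$ and $A\ge1$. In characteristic zero, every non-zero multiple
of $(\det X)^A$ has at least $\binom{A+D-1}{D-1}$ monomials.
\end{lemma}
\begin{proof}
Write the multiple as $\sum_\alpha c_\alpha X^\alpha=(\det X)^{B}P$, with
all $c_\alpha\ne0$, $B\ge A$, and $\det X\nmid P$. For a singular
matrix~$Y$, substitute the formal series $X_{ij}=Y_{ij}\exp(\xi_{ij})$.
Comparing the terms of degree $B$ in $\xi$ gives
\[ \frac1{B!}\sum_\alpha c_\alpha Y^\alpha\langle\alpha,\xi\rangle^B
   =P(Y)\,\ell_Y(\xi)^B,\qquad
   \ell_Y(\xi):=\sum_{i,j}Y_{ij}\operatorname{cof}_{ij}(Y)\,\xi_{ij}. \]
Let $\mathcal L$ be the span of the forms $\langle\alpha,\xi\rangle^B$. It
does not depend on~$Y$, and its dimension is at most the number of
monomials. It contains $\ell_Y^B$ for every singular $Y$ with $P(Y)\ne0$.
As the determinant is irreducible, these $Y$ are dense among singular
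matrices, so $\ell_Y^B\in\mathcal L$ for every singular~$Y$.

The matrices with all row and column sums zero form a space of
dimension~$D$. A general member $Y$ has rank $m-1$, and its cofactors are
then equal and non-zero. So $\langle Y,\xi\rangle^B\in\mathcal L$ for
general $Y$ in this space, and hence for all. These powers span the $B$th
symmetric power of a $D$-dimensional space. Thus
$\dim\mathcal L\ge\binom{B+D-1}{D-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
Let $m:=\lceil n/2\rceil$ and $r:=n-m+1$. Apply the construction of
Theorem~\ref{th:degree}(ii) in dimension~$r$. After reordering coordinates
and changing sign, $a=(A,-\beta)$ with $A=\|a\|$ and $\beta\in\ZZ^{r-1}$.
For large $n$, \eqref{eq:a} gives $A\ge(n\log h)^{\Omega(n)}$. Since $a$
is primitive, some $\beta_j$ is non-zero.

Replace each generator $\diag(t_1,\dots,t_r)$ by the $n\times n$ matrix
$\diag(t_1,1,\dots,1,t_2,\dots,t_r)$. Add the elementary matrices
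$1+E_{i,i+1}$ and $1+E_{i+1,i}$ for $1\le i<m$; these generate a dense
subgroup of $\SL_m$. The resulting closure is
\[ G=\{\diag(X,z): X\in\GL_m(K),\ z\in(K^\times)^{r-1},\
   (\det X)^A=z^\beta\}. \]
Take any defining set of polynomials in~$x$, and set the variables outside
these blocks to zero. Some member remains a non-zero polynomial $P(X,z)$,
and it gains no monomials.

In $K[X,z^{\pm1}]$, the element $(\det X)^A-z^\beta$ has zero set~$G$. It is
square-free, because its derivative in $z_j$ is a unit. It therefore
divides~$P$. Grade the ring by $\operatorname{sign}(\beta_j)\deg_{z_j}$.
The lowest homogeneous part of $P$ is then a multiple of $(\det X)^A$.
Hence the coefficient in $P$ of some monomial in $z$ is a non-zero multiple
of $(\det X)^A$. By Lemma~\ref{lem:sparse}, $P$ has at least
$(A/D)^{D-1}\ge(n\log h)^{\Omega(n^3)}$ monomials, where $D=(m-1)^2$.
\end{proof}

\section{Positive Characteristic}\label{sec:charp}

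Let $k,q,S,b$ be as in Theorem~\ref{th:charp}, with $S$ non-empty. The
logarithm and the Levi decomposition are no longer available. On the other
hand, unipotent elements have finite order, and valuations detect all
eigenvalues of infinite order.

\subsection{The Identity Component}
A cocharacter of $G$ is conjugate in $\GL_n(K)$ to a map
$z\mapsto\diag(z^{w_1},\dots,z^{w_n})$. We call $\max_i|w_i|$ its
\emph{size}.

\begin{lemma}\label{lem:cochar}
$G^\circ$ is generated by the images of cocharacters of size at most
$\Delta:=2\,(2n)!\,n!\,b$. Its degree as a subvariety of $K^{n^2+1}$ is at
most $n^{O(n^3)}b^{n^2}$.
\end{lemma}
\begin{proof}
Let $H$ be generated by the images of all cocharacters of $G$ of size at
most~$\Delta$. It is a closed connected normal subgroup. Put
$\ell:=2(2n)!$.

We first show that every word $\gamma$ of length at most $\ell$ has finite
order in $G/H$. Its unipotent part has finite order, so consider its
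semisimple part, which in some basis is
$\gamma_s=\diag(\alpha_1,\dots,\alpha_n)$. The group
$D:=\Zcl{\Gen{\gamma_s}}\le G$ consists of the diagonal matrices that
satisfy all multiplicative relations among the~$\alpha_i$. Let $v$ range
over the extensions to $K$ of the valuations attached to prime divisors.
Then $n!\,v(\alpha_i)\in\ZZ$ and $|v(\alpha_i)|\le\ell b$. Hence
\[ z\mapsto\diag\bigl(z^{n!\,v(\alpha_1)},\dots,z^{n!\,v(\alpha_n)}\bigr) \]
is a cocharacter of $D$ of size at most~$\Delta$. If a character $\chi$ of
$D$ is trivial on $D\cap H$, it follows that $v(\chi(\gamma_s))=0$ for
all~$v$. The coefficients of the minimal polynomial of $\chi(\gamma_s)$
over $k$ then have no poles, and so lie in~$\FF_q$. Thus $\chi(\gamma_s)$ is
a root of unity and $\chi$ has finite order. So $D/(D\cap H)$ is finite, as
required.

Let $G'$ be the quotient of $G/H$ by its unipotent radical. We show next
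that $G'$ is finite. The $\FF_p$-algebra generated by the adjoint action of
$S$ on $\Lie G'$ satisfies the standard identity of degree $2n^2$, since
$\dim G'\le n^2$. By Shirshov's height theorem~\cite{Shi}, it is spanned by
products of boundedly many powers of words of length at most
$2n^2\le\ell$. These words have finite order, so the algebra is finite.
The connected reductive group $G'^\circ$ therefore acts trivially on its
Lie algebra. It has no roots, and so is a torus, of dimension at most~$n$.

By \ref{F2}, the centraliser of this torus has index at most $(2n)!$
in~$G'$. By \ref{F3}, its intersection $\Gamma'$ with the image of $\Gamma$
is generated by finitely many words of length at most~$\ell$. As these have
finite order, the abelianisation of $\Gamma'$ is finite. The centre of
$\Gamma'$ has finite index, so its derived group is finite by Schur's
theorem. Hence $\Gamma'$ is finite, and by density so is~$G'$.

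Thus $(G/H)^\circ$ is unipotent. The image of $\Gamma$ in $G/H$ has a
finite-index subgroup that is finitely generated, nilpotent, and torsion,
hence finite. So $G/H$ is finite and $H=G^\circ$.

Finally, let $r:=\dim G\le n^2$. If a non-empty irreducible closed set
$Y$ is properly contained in~$H$, then multiplying it by the image of a
suitable generating cocharacter increases its dimension by one. Hence there
are cocharacters $\lambda_i$ of size at most $\Delta$ such that
$(z_1,\dots,z_r)\mapsto\lambda_1(z_1)\cdots\lambda_r(z_r)$ has dense image
in~$G^\circ$. The $n^2+1$ coordinates of this map are Laurent polynomials
with exponents in $[-n\Delta,n\Delta]^r$. Pull back $r$ general affine
hyperplanes and clear denominators. B\'ezout's inequality gives
$\deg G^\circ\le(2rn\Delta)^r\le n^{O(n^3)}b^{n^2}$.
\end{proof}

\subsection{The Components}

\begin{lemma}\label{lem:compp}
$\log[G:G^\circ]\le q^{O(n^6)}|S|^{n-1}$.
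\end{lemma}
\begin{proof}
Let $e_0:=\prod_j\Phi_j(q)^n$, the product being over the cyclotomic
polynomials $\Phi_j$ of degree at most~$n$. There are at most $2n^2$ of
them, so $e_0\le(q+1)^{2n^4}$.

For $\gamma\in\Gamma$ and large $i$, the matrix $\gamma':=\gamma^{p^i}$ is
diagonalisable with eigenvalues separable over~$k$. The units of
$K[\gamma']$ then form a $k$-torus $E$ of dimension at most~$n$. The
identity component $E'$ of $\Zcl{\Gen{\gamma'}}$ is a $k$-subtorus
contained in~$G^\circ$, and $\gamma'$ defines a torsion $k$-point of
$E/E'$. Apply Lemma~\ref{lem:torsion} with a $\sigma$ that induces the
$q$th power map on $\Zcl{\FF_q}$. Up to sign, $\det(q\sigma_*-1)$ is a
product of at most $n$ of the numbers $\Phi_j(q)$. So the order of this
point divides~$e_0$. Since $\Gamma$ meets every component, every element
of $G/G^\circ$ of order prime to $p$ has order dividing~$e_0$.

By \ref{F1}, $G/G^\circ$ is a quotient of a finite group $F\le\GL_n(K)$.
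For a prime other than $p$, a Sylow subgroup of $F$ is conjugate to a
group of monomial matrices. It thus has an abelian normal subgroup, of
index dividing $n!$, that is generated by $n$ elements. Its image in
$G/G^\circ$ has order dividing $m_0:=n!\,e_0^n\le q^{O(n^5)}$.

It follows that a Sylow $p$-subgroup $P$ of $G/G^\circ$ has index
dividing~$m_0$. By \ref{F3}, $P$ is generated by $m_0|S|$ elements. Being a
quotient of a group of unitriangular matrices, it has class at most $n-1$
and exponent at most~$p^n$. Each factor of its lower central series is
generated by $(m_0|S|)^{n-1}$ elements. Hence
$\log|P|\le n^2(m_0|S|)^{n-1}\log p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:charp}]
Over any algebraically closed field, the ideal of a smooth equidimensional
affine variety is generated by polynomials of degree at most the degree of
the variety~\cite{BJS}. As $\deg G=[G:G^\circ]\deg G^\circ$, the degree
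bound follows from Lemmas~\ref{lem:cochar} and~\ref{lem:compp}.

For $k=\FF_q(t_1,\dots,t_e)$, take projective space as the variety. Then $b$
and $C$ are at most exponential in the input length, so the degree bound
is doubly exponential. Run the algorithm of Section~\ref{sec:upper} over
$k$ with monomials in $x,y$. After clearing denominators, it performs
linear algebra on polynomial matrices whose size and degree are bounded by
a doubly exponential number~$N$. Fraction-free elimination does this with
$N^{O(e+1)}$ operations in~$\FF_q$.
\end{proof}

\subsection{Dependence on the Generators and the Poles}

\begin{example}[The degree depends on $|S|$]\label{ex:gens}
Take independent variables $t_{ij}$ over $\FF_p$, for $1\le i<n$ and
$1\le j\le m$, and let $S:=\{1+t_{ij}E_{i,i+1}\}$. Then $|S|=m(n-1)$, we
may take $b=1$, and $G$ is finite. Iterated commutators give all the
matrices $1+t_{1,j_1}\cdots t_{n-1,j_{n-1}}E_{1n}$. So $G$ meets the line
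$1+KE_{1n}$ in a finite set of at least $p^{m^{n-1}}$ points. Some defining
equation therefore has degree at least $p^{(|S|/(n-1))^{n-1}}$. For $m=2$
this is doubly exponential in~$n$, while the input has size polynomial
in~$n$.
\end{example}

\begin{example}[The exponent of $b$ is quadratic]\label{ex:poles}
Let $k=\FF_p(t)$, let $b$ be a power of~$p$, and let $n=2m+5$ with
$m\ge2$. Index the coordinates by $I\sqcup\{o_1,o_1',o_2,o_2'\}\sqcup J$,
where $I:=\ZZ/m\ZZ$ and $J:=\ZZ/(m+1)\ZZ$. Put $I_1:=I\setminus\{0\}$,
$J_1:=J$, $I_2:=\{0\}$, and $J_2:=J\setminus\{0\}$. For $l\in\{1,2\}$,
$i\in I_l$, and $j\in J_l$, define one-parameter groups
\[ u_{il}(z):=1+zE_{i,o_l}+z^bE_{i+1,o_l'},\qquad
   v_{lj}(z):=1+zE_{o_l,j}+z^bE_{o_l',j+1}. \]
Let $\lambda(z)$ scale the coordinates $o_1,o_2$ by $z$ and the coordinates
$o_1',o_2'$ by~$z^b$. Let $S$ consist of $\lambda(t)$ and all the
$u_{il}(1)$ and $v_{lj}(1)$. Poles have order at most~$b$.

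Conjugation by $\lambda$ rescales the parameters, so $G$ is generated by
the images of $\lambda$, the $u_{il}$, and the $v_{lj}$. The only
non-trivial commutators among the $u_{il}$ and $v_{lj}$ are the central
elements
\[ 1+zE_{ij}+z^bE_{i+1,j+1},\qquad(i,j)\in I\times J,\ (i,j)\ne(0,0). \]
Collecting factors shows that their products are exactly the elements of
$G$ that agree with the identity outside the $I\times J$ block.

The group $I\times J$ is cyclic of order $N:=m(m+1)$, generated by
$(1,1)$. Number the entries of the block accordingly as
$w_0,\dots,w_{N-1}$. These elements are then parametrised by
$w_i=z_i+z_{i-1}^b$, with indices modulo $N$ and $z_0=0$. Solving for
$z_1,\dots,z_{N-1}$ in turn expresses $w_0$ as a polynomial of degree
$b^{N-1}$ in $w_1,\dots,w_{N-1}$. Thus $G$ meets an affine subspace in an
irreducible hypersurface of that degree. Some defining equation has degree
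at least $b^{N-1}=b^{\,n^2/4-O(n)}$.
\end{example}

\section{Discussion}

\subsection{Chains of Linear Algebraic Groups}
The Component Lemma also reduces the bound $\exp^6(\mathrm{poly}(n))$
of~\cite{NPSSW} on the length of chains to a polynomial.

\begin{corollary}
Let $k$ be a fixed number field. If $G_1\subsetneq\dots\subsetneq G_\ell$
are closures of subgroups of $\GL_n(k)$, then $\ell=O(n^3\log n)$.
\end{corollary}
\begin{proof}
The identity component takes at most $n^2+1$ values along the chain. While
it is constant, the number of components at least doubles at each step. By
Lemma~\ref{lem:comp}, this lasts for $O(n\log n)$ steps.
\end{proof}

\subsection{Related Work}
For a single matrix, the exponent $n-1$ of $\log h$ already follows from
Masser's bound on multiplicative relations~\cite{Mas}. Applied in the
splitting field of the characteristic polynomial, that bound has the form
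$n^{O(n^2)}(\log h)^{n-1}$. Our Relation Lemma follows Masser in combining
a height gap with the geometry of numbers. The new ingredient is the joint
symmetry under $\Gamma$ and the Galois group. The use of Schreier
generators in this context comes from~\cite{NPSSW}.

Amzallag, Minchenko, and Pogudin~\cite{AMP} showed that every algebraic
subgroup of $\GL_n$ in characteristic zero can be multiplied by a torus to
give a group of degree at most $(4n)^{3n^2}$. Their bound concerns this
larger group, and involves no heights. The reduction through a Levi
decomposition, and the application of Jordan's theorem to a finite subgroup
meeting all components, both appear in their proof.

On the algorithmic side, the invariants of a loop with a single update
matrix can be computed in polynomial space~\cite{AKSV}. De
Graaf~\cite{dG} gives a practical algorithm for the Lie algebra and the
components of the closure in characteristic zero, without a complexity
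bound.

\subsection{Open Questions}
We do not know the best exponent of $n$ in Theorem~\ref{th:degree}; it is
at least~$1/2$. In positive characteristic, we have not optimised the
constant~$C$. Moreover, Example~\ref{ex:gens} uses a growing number of
variables, so we leave open whether the degree is singly exponential over a
fixed field such as $\FF_2(t)$.

\appendix
\section{Two Standard Arguments}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:hull}]
The entries of the representation $\rho(x):=\diag(1,x)^{\otimes d}$ span
the polynomials of degree at most~$d$. Let $\mathcal A$ be the linear span
of $\rho(H)$, which is a unital algebra. Then $I_d(H)$ consists of the
polynomials $\varphi\circ\rho$, where $\varphi$ is a linear form vanishing
on~$\mathcal A$. For any commutative $K$-algebra~$R$, the zeros of
$I_d(H)$ in $\GL_n(R)$ are therefore the matrices $g$ with
$\rho(g)\in\mathcal A\otimes R$. They are closed under products, and under
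inverses by the Cayley--Hamilton theorem. So $I_d(H)$ and $y\det x-1$
define an affine group scheme over~$K$. By Cartier's theorem
\cite[Sec.~11.4]{Wat}, such a scheme is reduced in characteristic zero.
The ideal they generate is thus radical, and the Nullstellensatz applies.
\end{proof}

\begin{proof}[Proof of \ref{H3}]
For a place $v$ of $k$, take the absolute value extending the usual one on
$\QQ_v$, and let $\|g\|_v$ be the operator norm for the maximum norm. Put
\[ \eta(g):=\sum_v\frac{[k_v:\QQ_v]}{[k:\QQ]}\log\max(1,\|g\|_v). \]
Then $\eta(gg')\le\eta(g)+\eta(g')$, and every eigenvalue $\alpha$ of $g$
satisfies $\hgt\alpha\le\eta(g)$. For $g\in S$ we have
$\eta(g)\le n^2\log h+\log n$. A $j\times j$ minor of $g$ has absolute
value at most $\|g\|_v^j$. Hence $\hgt(\det g)\le n\eta(g)$, and Cramer's
rule gives $\eta(g^{-1})\le(2n-1)\eta(g)+\log n$. Thus $\eta$ is
$O(n^3\log h)$ on $S\cup S^{-1}$, and \ref{H3} follows by subadditivity.
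\end{proof}

\end{document}
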